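\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\bbC}{\mathbb C}\newcommand{\bbN}{\mathbb N}
\newcommand{\bbQ}{\mathbb Q}\newcommand{\bbR}{\mathbb R}
\newcommand{\bbS}{\mathbb S}\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calc}{\mathcal C}\newcommand{\calh}{\mathcal H}
\newcommand{\calm}{\mathcal M}\newcommand{\calv}{\mathcal V}
\DeclareMathOperator{\aut}{aut}\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\colim}{colim}\DeclareMathOperator{\dist}{dist}
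\DeclareMathOperator{\Gen}{Gen}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\THH}{THH}\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TP}{TP}

\begin{document}

\title{Rational Injectivity of the Assembly Map in Algebraic $K$-Theory for Arbitrary Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Novikov conjecture in algebraic $K$-theory for every discrete group $G$: the assembly map $H_*(BG;K(\bbZ))\to K_*(\bbZ G)$ is rationally injective. B\"okstedt, Hsiang and Madsen showed this when the homology of $G$ is finitely generated in each degree. We also prove for every $G$ that the colimit of the Whitehead groups of its finite subgroups injects rationally into $\Wh(G)$. The proof combines the equivariant Chern character with an estimate for the denominators of rational cohomology classes on spaces of loops of bounded length.

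\smallskip\noindent
Key words: algebraic $K$-theory, assembly maps, cyclotomic trace.\\
Mathematics Subject Classification 2020: 19D50, 19D55, 19B28.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction and Results}

We prove the following statement, in which nothing is assumed about the group.

\begin{theorem}[$K$-theoretic Novikov conjecture]\label{novikov}
For every discrete group $G$ and every $n$ the assembly map
\[
\bigoplus_{j+r=n}H_j(BG;\bbQ)\otimes_\bbZ K_r(\bbZ)\longrightarrow K_n(\bbZ G)\otimes_\bbZ\bbQ
\]
is injective.
\end{theorem}

The same method detects classes coming from finite subgroups.

\begin{theorem}[Whitehead groups]\label{whitehead}
For every discrete group $G$ the map
\[
\colim_H\Wh(H)\otimes_\bbZ\bbQ\longrightarrow\Wh(G)\otimes_\bbZ\bbQ
\]
is injective. The colimit is taken over the finite subgroups $H\subseteq G$ and the homomorphisms between them given by conjugation in $G$.
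\end{theorem}

Both results follow from one theorem, which needs some notation. Write $M_\bbQ=M\otimes_\bbZ\bbQ$. For a finite cyclic subgroup $C\subseteq G$ let $C_GC$ be its centralizer and $W_GC=N_GC/C_GC$. Let $\theta_C$ be the idempotent in the rationalized Burnside ring of $C$ with mark $1$ at $C$ and mark $0$ at all proper subgroups. An element $x\in\pi^s_j(BC_GC_+)$ defines a class in $K_j(\bbZ[C_GC])$. We multiply it with $b\in K_r(\bbZ C)$, apply the homomorphism $C_GC\times C\to G$, and call the result $x\cdot b$. This defines
\[
\mu_n\colon\bigoplus_{(C)}\ \bigoplus_{\substack{j+r=n\\ r\ge0}}
H_j(BC_GC;\bbQ)\otimes_{\bbQ[W_GC]}\theta_C\,K_r(\bbZ C)_\bbQ\longrightarrow K_n(\bbZ G)_\bbQ,
\]
where $(C)$ runs through the conjugacy classes of finite cyclic subgroups. The equivariant Chern character identifies $\mu_n$ with the rationalized assembly map for connective $K$-theory and the family of finite subgroups, see \cite{L02,LRRV}.

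We say that a prime $p$ \emph{detects} the pair $(C,r)$, where $r\ge1$, if $p$ does not divide $|C|$ and $K_r(\bbZ C)_\bbQ\to K_r(\bbZ_pC;\bbZ_p)_\bbQ$ is injective.

\begin{theorem}[Main result]\label{main}
Let $G$ be a discrete group and $p$ a prime. Then $\mu_n$ is injective on the sum of all summands for which $r=0$ or $p$ detects $(C,r)$.
\end{theorem}

Theorem~\ref{novikov} settles a problem which goes back to Hsiang \cite{Hs}. B\"okstedt, Hsiang and Madsen \cite{BHM} introduced the cyclotomic trace to prove it when every $H_j(BG;\bbZ)$ is finitely generated. L\"uck, Reich, Rognes and Varisco \cite{LRRV} extended their work to $\mu_n$. They assume that all $H_j(BC_GC;\bbZ)$ are finitely generated, together with a weak form of the Leopoldt--Schneider conjecture. They obtain Theorem~\ref{whitehead} when these homology groups are finitely generated for $j=1,2$. Other known cases rest on geometric assumptions about $G$, see for instance \cite{BLR,RTY}. Yu \cite{Yu} treats all groups, but with the Schatten class operators as coefficients.

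Our argument has parallels with L\"uck's computation of $K^*(BG)_\bbQ$ in \cite{L07}. There a completed Borel theory is rationalized one orbit at a time, so that the equivariant Chern character reduces it to the $\theta_C$-parts for finite cyclic groups $C$. The result is then compared with the original theory, and Section~6 of \cite{L07} does this by bounding denominators. We use the same idempotents $\theta_C$ for topological cyclic homology, and we also have to control denominators. For an arbitrary group no uniform bound on denominators exists. Instead we show that on loops of length $\ell$ the denominators can be cleared at a cost of $\varepsilon\ell$ (Theorem~\ref{integrality}). On the other hand, a relation in $K$-theory holds to precision $m$ on loops whose length is linear in $m$. Together these two facts replace the finiteness assumption.

Several other ideas are borrowed. Linear growth against $p$-adic precision is the overconvergence of Monsky and Washnitzer \cite{MW}. Our index is a $p$-local variant of that of Fadell and Rabinowitz \cite{FR}. The map $\Psi$ of Section~\ref{sec:loops} is modelled on \cite{BCG}. Partial traces of Hessians were used to bound dimensions by Sha \cite{Sha}, and we use a covering argument of Douady and Oesterl\'e \cite{DO}. We associate the idea of studying an arbitrary group through high-dimensional chains made of short steps with the recent solution of the Bass conjecture \cite{OAI}. None of its results is used here.

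The sections are:

\medskip
\begin{tabular}{ll}
\ref{sec:cyclic}. & The Trace for a Finite Cyclic Group\\
\ref{sec:potential}. & Invariant Potentials on a Hilbert Sphere\\
\ref{sec:loops}. & Concentration of Long Loops\\
\ref{sec:denominators}. & Denominators on the Free Loop Space\\
\ref{sec:proof}. & Proof of the Main Result\\
\ref{sec:examples}. & Examples and Concluding Remarks
\end{tabular}

\section{The Trace for a Finite Cyclic Group}\label{sec:cyclic}

Fix a prime $p$ and put $\bbT=\bbR/\bbZ$. By a cyclotomic spectrum we mean a spectrum $Y$ with a $\bbT$-action and a map $\varphi\colon Y\to Y^{tC_p}$ which is equivariant for $\bbT\cong\bbT/C_p$, see \cite{NS}. Put
\[
\TC^-(Y)=Y^{h\bbT},\qquad\TP(Y)=(Y^{tC_p})^{h(\bbT/C_p)}.
\]
Let $\TC(Y)$ be the fiber of $\varphi-\can\colon\TC^-(Y)\to\TP(Y)$, with boundary map $\partial\colon\TP_{n+1}(Y)\to\TC_n(Y)$. It is the spectrum of cyclotomic maps from the sphere spectrum $\bbS$ to $Y$. We use that $\THH$ is a symmetric monoidal functor from small stable $\infty$-categories to cyclotomic spectra, and that the trace $K\to\TC(\THH)$ on non-connective $K$-theory is natural and multiplicative \cite{BGT,NS}. Since $K_n(\bbS[G])\to K_n(\bbZ G)$ is a rational isomorphism for $n\ge0$ \cite{W}, we may work with spherical group rings.

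Give $\bbZ_{(p)}$ the trivial cyclotomic structure. Then $\TC^-_*(\bbZ_{(p)})=\bbZ_{(p)}[t]$ and $\TP_*(\bbZ_{(p)})=\bbZ_p[t^{\pm1}]$, where $t$ has degree $-2$. If $C$ is cyclic of order prime to $p$, then $\bbZ_{(p)}\wedge\THH(\bbS[C])$ is the Eilenberg--MacLane spectrum of $\bbZ_{(p)}[C]$. For $i\ge1$ the map $\partial$ is thus a bijection from $\bbZ_p[C]\cdot t^{-i}$ to its group $\TC_{2i-1}$. So the trace of $b\in K_{2i-1}(\bbS[C])$ in this group can be written uniquely as
\begin{equation}\label{beta}
\partial\bigl(\beta(b)\,t^{-i}\bigr),\qquad\beta(b)=\sum_{h\in C}\beta_h(b)\cdot h\ \in\ \bbZ_p[C].
\end{equation}
Let $\Gen(C)$ be the set of generators of $C$.

\begin{lemma}\label{cyclic}
If $p$ detects $(C,2i-1)$, then the $\bbQ[\aut(C)]$-map
\[
\theta_C\,K_{2i-1}(\bbS[C])_\bbQ\xrightarrow{\ \beta\ }\bbQ_p[C]\longrightarrow\bbQ_p[\Gen(C)]
\]
is injective, where the second arrow is the projection.
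\end{lemma}

\begin{proof}
The $p$-complete topological cyclic homology of $\bbZ C$ agrees with $K_*(\bbZ_pC;\bbZ_p)$ in non-negative degrees \cite{HM}. Hence the trace from $K_{2i-1}(\bbS[C])$ to the $p$-completion of $\TC(\THH(\bbS[C]))$ is rationally injective. The cofiber of $\bbS_{(p)}\to\bbZ_{(p)}$ has finite homotopy groups, and $p$-complete $\TC$ is exact and lowers connectivity by at most one. So smashing $\THH(\bbS[C])$ with $\bbZ_{(p)}$ does not change the rationalized homotopy groups of $p$-complete $\TC$. Thus $\beta$ is rationally injective.

A finite $C$-set acts on perfect $\bbS[C]$-modules by an exact functor, so $\beta$ is linear over the Burnside ring. An element of $\bbQ_p[C]$ supported on non-generators is a sum of elements induced from proper subgroups, and $\theta_C$ kills it by Frobenius reciprocity. If $b=\theta_Cb$ lies in the kernel of our map, we get $\beta(b)=\theta_C\beta(b)=0$ and hence $b=0$.
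\end{proof}

\section{Invariant Potentials on a Hilbert Sphere}\label{sec:potential}

In Sections~\ref{sec:potential} to~\ref{sec:denominators} the group $G$ acts properly and cocompactly on a connected graph with vertex set $\calv$ and path metric $\dist$. Fix $x_0\in\calv$ and an integer $a\ge2$ such that stabilizers have order at most $a$, balls satisfy $|B(x,r)|\le a^r$, and $\calv=G\cdot B(x_0,a)$. In this section and the next, the letter $C$ denotes constants which depend only on $a$ and $p$. Put $\Gamma=G\times\bbT$.

The \emph{length} of a step function with values in $\calv$ is the sum of the distances by which it jumps. For a positive integer $\ell$ let $E_\ell$ be the space of right continuous step functions $\bbT\to\calv$ of length at most $\ell$. We topologize it as the realization of the cyclic set of tuples $(x_0',\dots,x_k')$ of cyclic length at most $\ell$, where barycentric coordinates record the time spent at each vertex. Then $E_\ell$ is a $\Gamma$-space and $G\backslash E_\ell$ is compact Hausdorff.

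\begin{definition}
The \emph{cost} of a complex $\bbT$-representation $V$ with weights $e_1,\dots,e_d\ge1$ is $\sum_i(1+v_p(e_i))$. For a closed $\Gamma$-invariant set $A\subseteq E_\ell$ let $\ind(A)$ be the least cost of a representation $V$ which admits a $G$-invariant $\bbT$-map $A\to V\setminus\{0\}$.
\end{definition}

By Tietze's theorem and averaging, such a map extends to a $G$-invariant $\bbT$-map $E_\ell\to V$. Hence
\begin{equation}\label{subadditive}
\ind(A\cup A')\le\ind(A)+\ind(A').
\end{equation}

The group $\Gamma$ acts on the real Hilbert space $L^2(\bbT;l^2(\calv))$ by $((g,\theta)y)(\theta')=g\cdot y(\theta'-\theta)$. Let $\calh$ be the subspace given by the frequencies $1,\dots,\ell^3$. Let $Q$ be the orthogonal projection onto $\calh$, and $S(\calh)$ the unit sphere. The space $\calh$ has complex coordinates $y_{x,\nu}$ for $x\in\calv$ and $1\le\nu\le\ell^3$, with $\|y\|^2=\sum|y_{x,\nu}|^2$. They are permuted by $G$, and $\bbT$ acts on $y_{x,\nu}$ with weight $\nu$. For $y\in\calh$ and $c\in L^2(\bbT;l^2(\calv))$ put
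\[
\|y\|_\infty=\max|y_{x,\nu}|,\qquad\|c\|_1=\sum_{x\in\calv}\|c(\cdot)_x\|_{L^2(\bbT)}.
\]
Then $\|Qc\|_1\le\|c\|_1$ and
\begin{equation}\label{holder}
|\langle y,c\rangle|\le\ell^{3/2}\,\|y\|_\infty\,\|c\|_1.
\end{equation}
We call $y\in S(\calh)$ \emph{$(n,\zeta)$-symmetric} if there are $z\in\calh$ and $g\in G$ such that $\|z\|\le1$, $\|y-z\|_\infty\le\zeta$ and $(g,1/n)z=z$. This condition is $\Gamma$-invariant.

\begin{lemma}\label{potential}
Let $0<\rho\le\delta\le1/4$ and $\sigma\le1$ satisfy
\[
\Upsilon:=\frac{\sigma-\rho-\delta}{2\delta(1+2\rho-\sigma)}\ge3.
\]
Let $\calc$ be a finite subset of the unit ball of $\calh$ and put $N=1+a\sum_{c\in\calc}\|c\|_1^2$. Let $A\subseteq E_\ell$ be closed and invariant. Let $F\colon A\to S(\calh)$ be a $\Gamma$-map, each value of which has inner product at least $\sigma$ with some element of $\Gamma\calc$.

Then for every integer $b\ge1$ and every $\zeta>0$ there are closed invariant sets with $A=A'\cup A''$ such that:
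\begin{enumerate}
\item $\ind(A')\le C\,b\,\delta^{-2}\bigl(1+\log(N\ell/\rho)/\log\Upsilon\bigr)$;
\item there is a $\Gamma$-map $A''\to S(\calh)$, each value of which is $(p^b,\zeta)$-symmetric and has inner product greater than $\delta$ with some element of $\Gamma\calc$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q\ge4$ be the least integer with $\Upsilon^q\ge40q^2N\ell^3\rho^{-5}$, and put $d=\lceil q/\delta^2\rceil$. We will get $\ind(A')\le bd$. This gives (a), because $\Upsilon^q/q^2\ge\Upsilon^{q/3}$.

\smallskip\noindent\emph{Step 1: The potential.}
Put $h(s)=\max(s-\delta,0)/(1+\rho-s)$ and $f=h^q$. Define
\[
P(y)=\sum_{c\in\calc}\ \sum_{g\in G}\ \int_\bbT f\bigl(\langle y,(g,\theta)c\rangle\bigr)\,d\theta.
\]
The Cauchy--Schwarz inequality gives
\[
\sum_{g\in G}\sup_\theta\langle y,(g,\theta)c\rangle^2\le a\,\|c\|_1^2\,\|y\|^2.
\]
So at most $N\|y\|^2/\delta^2$ pairs $(c,g)$ contribute to $P(y)$, and the sum is locally finite. Thus $P$ is a $\Gamma$-invariant function near $S(\calh)$ with bounded continuous derivatives up to order three. Put
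\[
\Theta=5q^2N(2\delta)^q\delta^{-4},\qquad\Omega=\{y\in S(\calh)\mid P(y)>2\Theta\}.
\]
A rotation by $|\theta|\le\rho/(2\pi\ell^3)$ moves a vector of $\calc$ by at most $\rho$, and $h(\sigma-\rho)=2\delta\Upsilon$. Hence $P\ge\rho(2\delta\Upsilon)^q/(\pi\ell^3)>2\Theta$ on $F(A)$, that is, $F(A)\subseteq\Omega$.

Consider the function $y\mapsto f(\langle y,c\rangle)$ on $S(\calh)$, where $\|c\|\le1$, and write $s=\langle y,c\rangle$. Its Hessian is $v\mapsto f''(s)\langle v,c\rangle^2-sf'(s)\|v\|^2$. The trace of this form on a tangent plane of dimension $2d$ is at most
\[
D(s)=(1-s^2)f''(s)-2d\,s f'(s).
\]
For $s\ge2\delta$ we have
\[
(1-s^2)\frac{f''}{f'}=(1-s^2)\Bigl(\frac{(q-1)(1+\rho-\delta)}{(s-\delta)(1+\rho-s)}+\frac2{1+\rho-s}\Bigr)
\le\frac{2(q-1)}\delta+4\le\frac{2q}\delta.
\]
Since $2ds\ge4q/\delta$ and $f'\ge f$, we get $D(s)\le-f(s)$. For $\delta<s\le2\delta$ we have $h\le2\delta$, $h'\le4$ and $h''\le16$, which gives $D(s)\le-f(s)+17q^2(2\delta)^{q-2}$. Summing up, the trace of the Hessian of $P$ on any tangent $2d$-plane is at most $-P+\Theta$. On $\Omega$ it is therefore at most $-\Theta$.

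\smallskip\noindent\emph{Step 2: The flow.}
Let $\Xi_T$ be the upward gradient flow of $P$ on $S(\calh)$. It is equivariant, maps $\Omega$ into itself, and has bounded first and second derivatives for fixed $T$. By Step~1 its derivative at a point of $\Omega$ multiplies $2d$-dimensional volumes by at most $e^{-\Theta T}$. We claim:
\begin{quote}
For compact $Z\subseteq\Omega$ and suitable large $T$, the set $\Xi_T(Z)$ is covered by finitely many balls whose radii $r_i$ make $\sum r_i^{2d}$ as small as we please.
\end{quote}
This is the argument of \cite{DO}, see also \cite[Chapter~V]{T}. Let $s_1\ge s_2\ge\cdots$ be the singular values of the derivative at $y\in\Omega$, so that $s_1\cdots s_{2d}\le e^{-\Theta T}$. Let $L\ge1$ be a bound for $s_1$ independent of $y$, and put $s=\max(s_{2d},e^{-\Theta T}L^{1-2d})$. The derivative maps the unit ball into the $s$-neighborhood of an ellipsoid with semi-axes $s_1,\dots,s_{2d-1}$. Up to a factor depending only on $d$, this neighborhood is covered by $\prod_{i<2d}(\max(s_i,s)/s)$ balls of radius $2s$. Moreover $s\prod_{i<2d}\max(s_i,s)\le e^{-\Theta T}$.

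There is $r_0>0$, independent of $y$, such that $\Xi_T$ differs from its linearization by at most $sr$ on the ball of radius $r\le r_0$ about $y$. The image of this ball is then covered by balls with $\sum r_i^{2d}\le C_de^{-\Theta T}r^{2d}$, where $C_d$ depends only on $d$. We discard the balls which miss $\Omega$ and double the others, so that their centers can be taken in $\Omega$. For a fixed large $T$ the new sum is at most $r^{2d}/2$. Starting from a finite cover of $Z$ and iterating proves the claim.

\smallskip\noindent\emph{Step 3: Invariant functions.}
Put $n=p^b$. We construct a $G$-invariant Lipschitz map $u\colon S(\calh)\to\bbC^J$ and $\eta>0$ with two properties. The map $u$ is $\bbT$-equivariant for a single weight $e$ with $v_p(e)<b$, and $|u(y)|\ge2\eta$ unless $y$ is $(n,\zeta)$-symmetric.

Let $m_1(y)\ge m_2(y)\ge\cdots$ be the moduli of the coordinates of $y$. Choose an integer $M\ge4/\zeta^2$, so that $m_{M+1}\le\zeta/2$. For a set $S$ of at most $M$ indices $(x,\nu)$, the stabilizer of $S$ in $G$ acts on $\bbC^S$ through a finite permutation group $\Pi_S$. Only finitely many isomorphism types of representations $(\Pi_S\times\bbT,\bbC^S)$ occur. Let $\Sigma_S\subseteq\bbC^S$ be the union of the fixed spaces of the elements $(\pi,1/n)$ for $\pi\in\Pi_S$.

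The isotropy group of a point outside $\Sigma_S$ projects to a finite subgroup of $\bbT$ whose order $e$ is not divisible by $n$. Hence some smooth $\Pi_S$-invariant function of weight $e$ is non-zero at this point. By compactness, finitely many such functions $\phi$ have no common zero on the part of the unit ball at distance at least $\zeta$ from $\Sigma_S$. Choose them once for each isomorphism type, and pass to powers so that all have the same weight $e$ with $v_p(e)<b$. Identify one $S$ in each $G$-orbit with its type, and transport the functions along the orbit.

Each $\phi$ gives one coordinate of $u$. Let $k$ be the cardinality of its type. The coordinate is
\[
y\mapsto(m_k(y)-m_{k+1}(y))\cdot\phi(y|_S)
\]
if $m_k>m_{k+1}$ and the set $S$ of the $k$ largest coordinates has the type of $\phi$. It is zero otherwise. This function is Lipschitz on the unit ball, since the $m_k$ are Lipschitz and $S$ is locally constant where $m_k>m_{k+1}$.

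Suppose that $y$ is not $(n,\zeta)$-symmetric. Then $m_1>\zeta$, so there is $k\le M$ with $m_{k+1}\le\zeta$ and $m_k-m_{k+1}\ge\zeta/(2M)$. The corresponding $y|_S$ has distance at least $\zeta$ from $\Sigma_S$, for otherwise its projection to a fixed space would serve as $z$. This gives the uniform lower bound for $|u(y)|$.

\smallskip\noindent\emph{Step 4: Conclusion.}
Choose a compact $Z\subseteq\Omega$ with $G\cdot Z=F(A)$. Put
\[
A'=\{|u\circ\Xi_T\circ F|\ge\eta\},\qquad A''=\{|u\circ\Xi_T\circ F|\le\eta\}.
\]
The map $\Xi_T\circ F$ on $A''$ satisfies (b), because $P>0$ on $\Omega$. By Step~2, the image of $A'$ in $\bbC^J$ is covered by balls with centers $z_i$ of norm at least $\eta$ and radii $r_i$, where $\sum r_i^{2d}$ is as small as we please.

Let $\Lambda\colon\bbC^J\to\bbC^d$ be a Gaussian random linear map. Fix $L'$ such that $\|\Lambda\|\le L'$ has probability at least $1/2$. The probability that $|\Lambda z_i|\le L'r_i$ is $O(r_i^{2d})$, with a constant independent of $T$. So for suitable $T$ some $\Lambda$ vanishes on none of the balls. We obtain a map from $A'$ to $\bbC^d\setminus\{0\}$ of weight $e$, whence $\ind(A')\le bd$.
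\end{proof}

\section{Concentration of Long Loops}\label{sec:loops}

A loop $\gamma\in E_\ell$ is \emph{$R$-concentrated} if it spends more than half of its time in one ball of radius $R$. This section is devoted to the following theorem. Its point is that $R$ does not depend on $\ell$.

\begin{theorem}[Concentration]\label{concentration}
For every $\varepsilon>0$ there is $R$ with the following property. For all large $\ell$ there are a representation $V$ of cost at most $\varepsilon\ell$ and a $G$-invariant $\bbT$-map $E_\ell\to V$ all of whose zeros are $R$-concentrated.
\end{theorem}

Put $\lambda=2\log(2a)$, so that $\sum_xe^{-\lambda\dist(x,y)/2}\le2$ for all $y\in\calv$. For a finitely supported probability measure $\mu$ on $\calv$ put $f_x(\mu)=\int\dist(x,y)\,d\mu(y)$. Let $\Psi(\mu)\in l^2(\calv)$ be the vector $(e^{-\lambda f_x(\mu)})_x$ divided by its norm. If $\mu$ is supported in $B(y,D)$, then
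\begin{equation}\label{decay}
0<\Psi(\mu)_x\le e^{\lambda(2D-\dist(x,y))}.
\end{equation}
If $\Delta_x=f_x(\mu')-f_x(\mu)$ satisfies $|\Delta_x|\le2$ for all $x$, then
\begin{equation}\label{variation}
\|\Psi(\mu')-\Psi(\mu)\|^2\le C\sum_x\Psi(\mu)_x^2\,\Delta_x^2,
\end{equation}
because $\Psi(\mu')$ is the normalization of $(e^{-\lambda\Delta_x}\Psi(\mu)_x)_x$.

Let $\kappa$ be a large integer, to be chosen later and independently of $\ell$. For a step function $\gamma$ put $\Psi_\gamma(\theta)=\Psi(\mu_\theta)$, where $\mu_\theta$ is the distribution of $\gamma$ on the window $[\theta,\theta+\kappa/\ell]$. The assignment $\gamma\mapsto\Psi_\gamma$ is a $\Gamma$-map from $E_\ell$ to $L^2(\bbT;l^2(\calv))$.

A \emph{cell} is an interval $[i/\ell,(i+1)/\ell)$. Let $v_i$ be the total length of the jumps of $\gamma$ in the $i$-th cell, and let $M\ge1$ be an integer. Divide this cell into $M(v_i+1)$ equal pieces. An \emph{$M$-rounding} of $\gamma$ is a function which is constant on every piece and takes there one of the values of $\gamma$ on that piece. Rounding does not increase length.

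\begin{lemma}\label{rounding}
\begin{enumerate}
\item Every $M$-rounding $\gamma'$ of $\gamma$ satisfies $\|\Psi_\gamma(\theta)-\Psi_{\gamma'}(\theta)\|\le C/M$ for all $\theta$.
\item Every $\gamma\in E_\ell$ has a $1$-rounding $\gamma'$ with $\|\Psi_\gamma-\Psi_{\gamma'}\|^2\le C/\kappa$.
\item Fix at most $D$ consecutive cells. The step functions on them with length at most $D$ and values in $B(x_0,D+a)$ have altogether at most $C^{MD}$ different $M$-roundings.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\theta$ and $x$. The difference $\Delta_x$ is a sum of one term for each piece meeting the window. A piece of the $i$-th cell which contains jumps of total length $v$ contributes at most $v/(\kappa M(v_i+1))$ in absolute value. So the absolute values add up to at most $1/(\kappa M)$ in each cell. The window meets at most $\kappa+1$ cells. Hence $|\Delta_x|\le2/M$, and \eqref{variation} gives (a).

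For (b), evaluate $\gamma$ at a uniformly distributed point of each piece, independently for different pieces. All terms have mean zero, except for the two at the ends of the window. Hence the expectation of $\Delta_x^2$ is at most $C/\kappa$. Now apply \eqref{variation} and integrate over $\theta$.

For (c), there are at most $4^D$ choices for the numbers $v_i$, and each gives at most $2MD$ pieces. There are at most $2^{3MD}$ choices for the sizes of the jumps between consecutive pieces, and then at most $a^{2D+a}$ choices for the values.
\end{proof}

Lemma~\ref{potential} leaves us with nearly symmetric vectors. These will turn out to be correlated with functions that repeat one short pattern.

\begin{definition}
Let $w\ge\max(2^{20},a)$ be a power of $p$. Put $n=w^{50}$ and $D=w\ell/n$, and assume $n\le\ell/\kappa$. A \emph{helix of level $w$} is a function
\[
c=\sum_{0\le i<\lfloor n/k\rfloor}(g,k/n)^i\bigl(\Psi_\gamma\cdot1_{[0,1/n)}\bigr).
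\]
Here $1\le k\le n$, the element $g\in G$ satisfies $\dist(x_0,gx_0)\le D$, and $\gamma\colon[0,2/n)\to B(x_0,D)$ is a step function of length at most $D$.
\end{definition}

The summands have disjoint supports, so $\|c(\theta)\|\le1$ for all $\theta$. By \eqref{decay} we have $\|c\|_1\le2ne^{2\lambda D}$, and $\|\Psi_\gamma\|_1\le2e^{2\lambda\ell}$ for $\gamma\in E_\ell$. From now on let $\zeta=\zeta(\ell)$ be so small that $\ell^{3/2}\zeta\|c\|_1\le1/\ell$ for all helices $c$ and all $c=\Psi_\gamma$ with $\gamma\in E_\ell$.

\begin{lemma}\label{helix}
Let $w$ be as above. Put $w'=w^{10}$ and $n'=(w')^{50}$, and assume $n'\le\ell/\kappa$. Let $c$ be a helix of level $w$, or $c=\Psi_\gamma$ with $\gamma\in E_\ell$. Suppose that $y$ is $(n',\zeta)$-symmetric and $\langle y,c\rangle>1/(16w)$. Then $\langle y,c'\rangle>1/w'$ for a $\Gamma$-translate $c'$ of a helix of level $w'$.
\end{lemma}

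\begin{proof}
Choose $z$ as in the definition of symmetry, fixed by $\chi=(g,1/n')$. By \eqref{holder} we have $\langle z,c\rangle>\delta:=1/(20w)$. Let $c_i$ be the restriction of $c$ to $[i/n',(i+1)/n')$, extended by zero, and put $r_i=n'\langle z,c_i\rangle$. The vector $z$ has the same norm on all these intervals. So $r_i\le1$, and the average of the $r_i$ exceeds $\delta$.

Group the intervals into $m=n'/w^4$ blocks of $w^4$ consecutive intervals. Since $w^{50}$ divides $m$, the function $c$ is on each block either zero or of the form $\Psi_\omega$. Here $\omega$ is a step function on the union of this block and the next, and the lengths of all these $\omega$ add up to at most $2w\ell$. At most $\delta m/2$ of them have length greater than
\[
D_1=\frac{4w\ell}{\delta m}=\frac{80w^6\ell}{n'}.
\]
So there is a block for which $\omega$ has length at most $D_1$ and the average of the $r_i$ exceeds $\delta/2$. In this block, $r_i>\delta/4$ holds for $J\ge\delta w^4/4\ge32/\delta^2$ indices $i$.

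For these indices the vectors $\sqrt{n'}\,\chi^{-i}c_i$ have norm at most $1$. Each has inner product greater than $\delta/4$ with $\sqrt{n'}\,z\cdot1_{[0,1/n')}$, which also has norm at most $1$. So their sum has squared norm at least $J^2\delta^2/16$. The diagonal terms contribute at most $J\le J^2\delta^2/32$. Hence two of the vectors, with indices $i$ and $i+k$ where $0<k<w^4$, have inner product at least $\delta^2/32$.

Let $x$ be a value of $\omega$. For some $\theta$ in the $i$-th interval we obtain, using \eqref{decay},
\[
\frac{\delta^2}{32}\le\langle g^kc(\theta),c(\theta+k/n')\rangle\le2e^{4\lambda D_1}e^{-\lambda\dist(x,g^kx)/2}.
\]
Therefore $\dist(x,g^kx)\le9D_1$. We can translate $x$ into $B(x_0,a)$, and $9D_1+2a\le w'\ell/n'$. So
\[
c'=\sum_{0\le l<\lfloor n'/k\rfloor}\chi^{kl}c_i
\]
is a $\Gamma$-translate of a helix of level $w'$. Finally,
\[
\langle y,c'\rangle\ge\langle z,c'\rangle-\frac1\ell
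=\Bigl\lfloor\frac{n'}k\Bigr\rfloor\frac{r_i}{n'}-\frac1\ell
\ge\frac1{160w^5}-\frac1\ell>\frac1{w'}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{concentration}]
We will choose a large integer $B$, then $\kappa$, and then let $\ell$ be large. Put
\[
A_0=\{\gamma\in E_\ell\mid\|Q\Psi_\gamma\|\ge1/20\}.
\]
It suffices to show that loops outside $A_0$ are $R$-concentrated for some $R=R(\kappa)$, and that $\ind(A_0)\le\varepsilon\ell$.

Let $\gamma\notin A_0$. By \eqref{variation} the function $\Psi_\gamma$ is Lipschitz with constant $C\ell^2$. So its part with frequencies above $\ell^3$ has norm at most $C/\ell$, and $\Psi_\gamma$ is within $1/10$ of its mean value $\overline\Psi$ in $L^2$. Thus $\|\Psi_\gamma(\theta)-\overline\Psi\|\le1/4$ outside a set of measure $0.16$. The length of $\gamma$ on a window is at most $\kappa$ on average, hence at most $10\kappa$ outside a set of measure $0.1$. Call $\theta$ good if it avoids both sets.

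By \eqref{decay} there is $R_0=R_0(\kappa)$ such that, for good $\theta$, the part of $\Psi_\gamma(\theta)$ outside $B(\gamma(\theta),R_0)$ has norm at most $1/10$. For good $\theta$ and $\theta'$ we have $\langle\Psi_\gamma(\theta),\Psi_\gamma(\theta')\rangle\ge7/8$, so the two balls meet. Hence $\gamma$ is $2R_0$-concentrated.

To estimate $\ind(A_0)$, choose integers $B'\in[B,10B]$ and $I\ge1$ such that the numbers
\[
w_i=p^{10^iB'},\qquad n_i=w_i^{50}\qquad(0\le i\le I)
\]
satisfy $\ell^{0.6}\le n_I\le\ell^{0.7}$. This is possible for $B\ge6$ and large $\ell$. We construct closed invariant sets $A_0\supseteq A_1\supseteq\dots\supseteq A_I$. For $i\ge1$ the set $A_i$ will carry a $\Gamma$-map to $S(\calh)$, each value of which has inner product greater than $1/w_i$ with a translate of a helix of level $w_i$.

On $A_0$ take $F(\gamma)=Q\Psi_\gamma/\|Q\Psi_\gamma\|$. Consider the $1$-roundings $\gamma'$ of those loops in $E_\ell$ which have values in $B(x_0,\ell+a)$. Let $\calc$ consist of the vectors $Q\Psi_{\gamma'}/\|Q\Psi_{\gamma'}\|$ for which $\|Q\Psi_{\gamma'}\|\ge1/40$. By Lemma~\ref{rounding}~(b) and (c), Lemma~\ref{potential} applies with
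\[
\delta=1/4,\quad\rho=C/\kappa,\quad\sigma=1-\rho,\quad\Upsilon\ge1/(3\rho),\quad N\le C^\ell,\quad p^b=n_1.
\]
We obtain $A_0=A_0'\cup A_1$ with $\ind(A_0')\le CB\ell/\log\kappa$. The values of the new map on $A_1$ have inner product greater than $1/160$ with a translate of some $\Psi_{\gamma'}$. Lemma~\ref{helix} with $w=w_0$ shows that $A_1$ is as required.

Suppose that $A_i$ has been constructed for some $1\le i\le I$. Write $w=w_i$ and $n=n_i$. In the definition of a helix, extend $\gamma$ constantly to a union of cells and replace it by an $M$-rounding with $M=\lceil Cw\rceil$. The result is again a helix of level $w$, and it is within $1/(2w)$ of the old one by Lemma~\ref{rounding}~(a). Let $\calc$ be the image under $Q$ of these rounded helices. Lemma~\ref{rounding}~(c) and $\ell/n\ge\ell^{0.3}$ give $\log N\le Cw^2\ell/n$. Apply Lemma~\ref{potential} with $\sigma=1/(2w)$ and $\delta=\rho=1/(16w)$. We get $A_i=A_i'\cup A_i''$ with
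\[
\ind(A_i')\le C\,b\,w^4\ell/n.
\]

If $i<I$, take $p^b=n_{i+1}$ and $A_{i+1}=A_i''$. This set is as required by Lemma~\ref{helix}, and $\ind(A_i')\le C\ell/w_i$.

If $i=I$, we choose $b$ so large that $A_I''$ is empty. A point of $A_I''$ yields a vector $z$ of norm at most $1$, fixed by some $(g,p^{-b})$, with $\langle z,c\rangle>\delta/2$ for a translate $c$ of a helix of level $w$. By \eqref{holder} some coordinate $z_{x,\nu}$ has modulus at least $\alpha=\delta/(2\ell^{3/2}\|c\|_1)$. The orbit of $x$ under $g$ then has cardinality $o\le\alpha^{-2}$, and $p^b$ divides $o\nu$. This forces $b\le Cw\ell/n$. Taking $b$ just above this bound, we get
\[
\ind(A_I)\le Cw^5\ell^2/n^2=C\ell^2n^{-1.9}\le C\ell^{0.86}.
\]

Now \eqref{subadditive} yields
\[
\ind(A_0)\le CB\ell/\log\kappa+C\,2^{-B}\ell+C\ell^{0.86}.
\]
Choosing first $B$, then $\kappa$ and then $\ell$ large makes this at most $\varepsilon\ell$.
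\end{proof}

\section{Denominators on the Free Loop Space}\label{sec:denominators}

Let $\Lambda_\ell$ be the realization of the cyclic set of tuples
\[
(v_0,g_0,\dots,v_k,g_k)\in(\calv\times G)^{k+1}\quad\text{with}\quad\sum_{i=0}^k\dist(v_i,g_iv_{i+1})\le\ell,
\]
where $v_{k+1}=v_0$. The union $\Lambda$ of the $\Lambda_\ell$ is the cyclic nerve of a groupoid equivalent to $G$. It is therefore a model for the free loop space $LBG$. For $g\in G$ let $\Lambda^g$ be the component on which $g_0\cdots g_k$ is conjugate to $g$, and put $\Lambda^g_\ell=\Lambda^g\cap\Lambda_\ell$. Then $\Lambda^g\simeq BZ$ for $Z=C_G\langle g\rangle$.

Suppose that $g$ has finite order $o$. Given a simplex of $\Lambda^g$, choose $h\in G$ with $hg_0\cdots g_kh^{-1}=g$. A point of this simplex defines a step function on $[0,1)$ with successive values $hg_0\cdots g_{i-1}v_i$. Extend it to $\bbR$ by $\gamma(\theta+1)=g\gamma(\theta)$. The loop $\theta\mapsto\gamma(o\theta)$ is well defined up to the action of $Z$. We obtain a map
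\begin{equation}\label{unwind}
\Lambda^g_\ell\longrightarrow Z\backslash E_{o\ell},
\end{equation}
under which rotation by $\theta$ corresponds to rotation by $\theta/o$.

Let $\Delta$ be the full simplicial complex on $\calv$, viewed as the space of finitely supported probability measures. Taking the distribution of the loop above gives a $\bbT$-invariant map $\Lambda^g\to Z\backslash\Delta^g$. The fixed set $\Delta^g$ is a contractible proper $Z$-complex, so $H^*(Z\backslash\Delta^g;\bbQ)=H^*(BZ;\bbQ)$. In this way every $\omega\in H^j(BZ;\bbQ)$ extends to a class in the Borel cohomology $H^j_\bbT(\Lambda^g;\bbQ)$, which we also call $\omega$.

\begin{theorem}[Integrality]\label{integrality}
Fix $g$ of finite order, $\omega\in H^j(BZ;\bbQ)$ and $\varepsilon>0$. For all large $\ell$ and all integers $d\ge\varepsilon\ell$, the class $(pt)^d\omega$ lies in the image of
\[
H^{j+2d}_\bbT(\Lambda^g_\ell;\bbZ_{(p)})\longrightarrow H^{j+2d}_\bbT(\Lambda^g_\ell;\bbQ).
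\]
\end{theorem}

\begin{proof}
Theorem~\ref{concentration} gives $R$ and, for large $\ell$, a map $E_{o\ell}\to V$ where $V$ has cost at most $\varepsilon\ell/2$. Compose it with \eqref{unwind} and raise all coordinates to the $o$-th power. The result is a $\bbT$-map $f\colon\Lambda^g_\ell\to V$. Its zero set $X$ lies in the open invariant set $O\subseteq\Lambda_\ell^g$ on which the distribution $\mu$ gives mass greater than $1/2$ to a ball of radius $R$.

For such $\mu$ let $\mu'$ be the probability measure proportional to
\[
x\mapsto\max\bigl(\mu(B(x,R))-1/2,\,0\bigr).
\]
It is $g$-invariant and lies in the subcomplex $\Delta_R\subseteq\Delta$ of simplices of diameter at most $2R$. The linear homotopy from $\mu$ to $\mu'$ shows that $\omega|_O$ is pulled back from $Z\backslash\Delta_R^g$. This is a compact polyhedron, since $\Delta_R$ has finitely many $G$-orbits of simplices and their stabilizers are finite. Hence $p^e\omega|_O$ lifts to a class $\omega'$ with coefficients in $\bbZ_{(p)}$, for some $e$ independent of $\ell$.

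Let $U$ be the pullback under $f$ of the Thom class of $V$. Then $U\cup\omega'$ lies in
\[
H^*_\bbT(O,O\setminus X;\bbZ_{(p)})\cong H^*_\bbT(\Lambda^g_\ell,\Lambda^g_\ell\setminus X;\bbZ_{(p)}).
\]
Its image in $H^*_\bbT(\Lambda^g_\ell;\bbQ)$ is $p^e\omega$ times the Euler class of $V$. That Euler class is $t^{\dim V}$ times the product of the weights. For large $\ell$ its product with $p^e$ therefore divides $(pt)^d$ in $\bbZ_{(p)}[t]$.
\end{proof}

\section{Proof of the Main Result}\label{sec:proof}

We keep track of lengths in $K$-theory by a central variable $\tau$. Put $k=\bbS[\tau]=\Sigma^\infty_+\bbN$. With the trivial $\bbT$-action and the Frobenius $\tau\mapsto\tau^p$, this is a cyclotomic $\THH(k)$-algebra \cite[Section~11]{BMS}. For a $k$-algebra or a $k$-linear category $R$ put
\[
T(R)=\bbZ_{(p)}\wedge\THH(R)\wedge_{\THH(k)}k.
\]
This is a cyclotomic $k$-module, natural for $k$-linear exact functors between the categories of perfect modules. The trace gives a multiplicative transformation $K(R)\to\TC(T(R))$.

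\begin{lemma}\label{approximation}
There is a filtered system of $k$-algebras $B_\alpha$ with $B_\alpha[\tau^{-1}]=0$, together with compatible $k$-linear functors $\Perf(B_\alpha)\to\Perf(k)$, such that the following holds for every $R$.
\begin{enumerate}
\item Let $K^\alpha(R)$ be the cofiber of $K(B_\alpha\wedge_kR)\to K(R)$. Then $\colim_\alpha K^\alpha(R)\simeq K(R[\tau^{-1}])$.
\item For each $\alpha$ there is $L\ge1$ such that multiplication by $\tau^L$ on $T(B_\alpha\wedge_kR)$ is null as a map of spectra with $C_p$-action.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be the endomorphism algebra of the $k$-module $k/\tau$. Then $\Perf(B\wedge_kR)$ is the kernel of the localization $\Perf(R)\to\Perf(R[\tau^{-1}])$. Write $B$ as a filtered colimit of compact associative $k$-algebras $B_\alpha$. Since $\tau^2=0$ in $\pi_0B$, we may assume the same for every $B_\alpha$. Non-connective $K$-theory is localizing and commutes with filtered colimits, so (a) follows.

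Fix $\alpha$. The fiber of the multiplication $B_\alpha\wedge_kB_\alpha\to B_\alpha$ corepresents derivations \cite[Section~7.3.5]{HA}. As $B_\alpha$ is a compact algebra, this fiber is a compact bimodule, and hence so is $B_\alpha$. Since $B_\alpha[\tau^{-1}]=0$, some power $\tau^e$ is null as an endomorphism of the bimodule $B_\alpha$.

The $p$-fold subdivided cyclic bar construction
\[
M\longmapsto\bigl|\,[q]\mapsto(M\wedge_kB_\alpha^{\wedge_kq})^{\wedge_kp}\,\bigr|
\]
is a functor from bimodules to $k$-modules with $C_p$-action. It preserves the zero object, and therefore null maps. It sends $B_\alpha$ to $\THH(B_\alpha)\wedge_{\THH(k)}k$, and it sends $\tau^e$ to multiplication by $(\tau^e)^{\wedge p}\colon k\to k$. The last map is equivariantly equal to $\tau^{pe}$, because it comes from a map of discrete $\bbN$-sets. Smashing over $k$ with $T(R)$ gives (b) with $L=pe$.
\end{proof}

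Next we introduce the finite precision at which we compute. Let $S_m$ be the unit sphere in the sum of $m$ copies of the $\bbT$-representation of weight $p$. For a cyclotomic $\bbZ_{(p)}$-module $Y$ define graded groups
\[
H^-_m(Y)=\pi_*F(S_{m+},Y^{hC_p})^{h(\bbT/C_p)},\qquad
H^t_m(Y)=\pi_*F(S_{m+},Y^{tC_p})^{h(\bbT/C_p)}.
\]
They receive maps from $\TC^-_*(Y)$ and $\TP_*(Y)$. There are compatible natural maps
\[
\can,\ \varphi\colon H^-_m(Y)\to H^t_m(Y).
\]
To define $\varphi$, write $H^-_m(Y)=\pi_*F(S_{m+},Y)^{h\bbT}$, restrict along the $p$-th power map from the sphere of weight $1$ to $S_m$, and apply the Frobenius. The Euler class of $S_m$ is $(pt)^m$, so
\begin{equation}\label{coefficients}
H^-_m(\bbZ_{(p)})=\bbZ_{(p)}[t]/(pt)^m,\qquad H^t_m(\bbZ_{(p)})=\bbZ/p^m[t^{\pm1}].
\end{equation}
In general $H^-_m(Y)$ and $H^t_m(Y)$ are modules over these rings. The two functors and the map $\can$ depend only on the $\bbT$-action.

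For $h\in C$ let $\iota_h\colon\pi^s_j(BC_GC_+)\to H_j(LBG;\bbQ_p)$ be the Hurewicz map followed by the maps induced by $BC_GC\to BC_G\langle h\rangle\subseteq LBG$.

\begin{proposition}\label{detection}
Let $G$ be any group. For finitely many indices $\nu$ let $C_\nu\subseteq G$ be finite cyclic of order prime to $p$, and let
\[
x_\nu\in\pi^s_{j_\nu}((BC_GC_\nu)_+),\qquad b_\nu\in K_{2i_\nu-1}(\bbS[C_\nu]),
\]
where $i_\nu\ge1$ and $j_\nu+2i_\nu-1=n$. Suppose that $\sum_\nu x_\nu\cdot b_\nu=0$ in $K_n(\bbS[G])$. If $j$ is the smallest of the $j_\nu$, then
\[
\sum_{j_\nu=j}\ \sum_{h\in C_\nu}\beta_h(b_\nu)\cdot\iota_h(x_\nu)=0\quad\text{in }H_j(LBG;\bbQ_p).
\]
\end{proposition}

\begin{proof}
The data and the relation come from a finitely generated subgroup, so we may assume that $G$ is finitely generated. Fix $g\in G$ of finite order and $\omega\in H^j(BC_G\langle g\rangle;\bbQ)$. Regard $\omega$ as a class on $LBG$ which vanishes on all other components. We must show that
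\[
\varrho=\sum_{j_\nu=j}\ \sum_{h\in C_\nu}\beta_h(b_\nu)\,\langle\omega,\iota_h(x_\nu)\rangle\ \in\ \bbQ_p
\]
is zero.

\smallskip\noindent\emph{Step 1: A model which records lengths.}
Enlarge a Cayley graph of $G$ by the vertex sets $G/C_\nu$, joining every coset to its elements. In the resulting graph each $C_\nu$ fixes a vertex $v_\nu$. Let $\calm$ be the category with object set $\calv$ whose morphisms $v'\to v$ are the pairs $(g',\ell)\in G\times\bbN$ with $\dist(v,g'v')\le\ell$. Composition is the multiplication in $G\times\bbN$. The morphism sets are free $\bbN$-sets, and $R=\Sigma^\infty_+\calm$ is a $k$-linear category. The category $R[\tau^{-1}]$ is Morita equivalent to $\bbS[G\times\bbZ]$.

The cyclic bar construction of $\calm$ relative to $\bbN$ is $\coprod_\ell\Lambda_\ell$. Hence
\begin{equation}\label{weights}
T(R)=\bigvee_{\ell\ge0}\bbZ_{(p)}\wedge\Lambda_{\ell+},\qquad
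T(R[\tau^{-1}])=\bigvee_{\ell\in\bbZ}\bbZ_{(p)}\wedge\Lambda_+,
\end{equation}
where $\tau$ acts by the inclusions and raises the weight $\ell$ by one. The Frobenius maps of $\THH(R)$, $\THH(k)$ and $k$ come from compatible maps of spaces to their homotopy $C_p$-fixed points, see \cite[Section~IV.3]{NS} and \cite[Section~11]{BMS}. So the Frobenius of $T(R)$ lifts equivariantly to $T(R)^{hC_p}$. Thus on $H^-_m(T(R))$ we have
\begin{equation}\label{lift}
\varphi=\can\circ\,\widetilde\varphi
\end{equation}
for an endomorphism $\widetilde\varphi$ which preserves the homotopical degree.

\smallskip\noindent\emph{Step 2: The trace of the relation.}
Let $R_\nu$ be the spherical monoid ring of the pairs $(z,\ell)\in C_GC_\nu\times\bbN$ with $\dist(v_\nu,zv_\nu)\le\ell$. Since $C_\nu$ fixes $v_\nu$, there is a $k$-linear functor $R_\nu\wedge\bbS[C_\nu]\to R$. The element $x_\nu$ defines a class in the $K$-theory of $R_\nu[\tau^{-1}]=\bbS[C_GC_\nu\times\bbZ]$. By Lemma~\ref{approximation}~(a) we find $\alpha$ and lifts $\widetilde x_\nu\in K^\alpha_{j_\nu}(R_\nu)$ such that
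\[
\sum_\nu\widetilde x_\nu\cdot b_\nu=0\quad\text{in }K^\alpha_n(R).
\]
Fix this $\alpha$ and the corresponding $L$. Define $U$ by the cofiber sequence
\begin{equation}\label{cofiber}
T(B_\alpha\wedge_kR)\longrightarrow T(R)\longrightarrow U.
\end{equation}
The trace maps $K^\alpha(R)$ to $\TC(U)$, and $U$ maps to $T(R[\tau^{-1}])$.

Multiplication with the trace of $\widetilde x_\nu$ is a cyclotomic map $\Sigma^{j_\nu}\bbZ_{(p)}\wedge\THH(\bbS[C_\nu])\to U$. Let $\xi_{\nu,h}\in\TC^-_{j_\nu}(U)$ be the image of $h\in C_\nu$. The trace of a class coming from $BC_GC_\nu$ is given by constant loops. Hence the underlying class of $\xi_{\nu,h}$ in $T(R[\tau^{-1}])$ has weight zero and represents $\iota_h(x_\nu)$. By \eqref{beta} and the naturality of $\partial$, the trace of our relation says that there is $y\in\TC^-_{n+1}(U)$ with
\begin{equation}\label{relation}
\varphi(y)-\can(y)=\sum_{\nu,h}\beta_h(b_\nu)\,t^{-i_\nu}\can(\xi_{\nu,h}).
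\end{equation}
All $j_\nu$ have the same parity, so the possible sign can be absorbed into $y$.

\smallskip\noindent\emph{Step 3: Passing to loops of linear length.}
Let $m$ be a large even integer and put $e=Lm$. The space $S_m$ is built from $m$ free $\bbT/C_p$-cells. So by Lemma~\ref{approximation}~(b) the element $\tau^e$ annihilates both $H^-_m$ and $H^t_m$ of the first term of \eqref{cofiber}. In particular there are $y'$ and $\xi'_{\nu,h}$ in $H^-_m(T(R))$ which map to $\tau^ey$ and $\tau^e\xi_{\nu,h}$ in $H^-_m(U)$.

Choose integers $\beta_{\nu,h}\equiv\beta_h(b_\nu)\bmod p^m$. Let $i$ be the largest of the $i_\nu$, so that $j=n+1-2i$. Consider the element
\[
z_0=t^i\,\widetilde\varphi(y')-\tau^{(p-1)e}\Bigl(t^iy'+\sum_{\nu,h}\beta_{\nu,h}\,t^{i-i_\nu}\,\xi'_{\nu,h}\Bigr)
\]
of degree $j$ in $H^-_m(T(R))$. We have $\varphi(\tau^ey)=\tau^{pe}\varphi(y)$. So \eqref{lift} and \eqref{relation} show that $\can(z_0)$ maps to zero in $H^t_m(U)$. By exactness $\can(\tau^ez_0)=0$.

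Put $\ell=(p+1)Lm$. Project $\tau^ez_0$ to the summand $\bbZ_{(p)}\wedge\Lambda^g_{\ell+}$ of \eqref{weights}. We obtain an element of degree $j$,
\[
z\in H^-_m(\bbZ_{(p)}\wedge\Lambda^g_{\ell+})\quad\text{with}\quad\can(z)=0.
\]

\smallskip\noindent\emph{Step 4: Evaluation.}
The class $\omega$ is a $\bbT$-map $\bbZ_{(p)}\wedge\Lambda^g_{\ell+}\to\Sigma^j\bbQ$. On $H^-_m$ it induces a $t$-linear map of degree $-j$ to $\bbQ[t]/t^m$. This map vanishes in degrees above $j$. In degree $j$ it is the evaluation of $\omega$ on the underlying homology class.

The elements $y'$ and $\widetilde\varphi(y')$ have degree $n+1>j$, so they do not contribute to $\omega(z)$. Neither do the $\xi'_{\nu,h}$ with $j_\nu>j$. For $j_\nu=j$ the element $\tau^{pe}\xi'_{\nu,h}$ maps to $\tau^\ell\xi_{\nu,h}$, so its component of weight $\ell$ represents $\iota_h(x_\nu)$ in $\Lambda$. Therefore $\omega(z)=-\varrho_m$, where
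\[
\varrho_m=\sum_{j_\nu=j}\ \sum_{h\in C_\nu}\beta_{\nu,h}\,\langle\omega,\iota_h(x_\nu)\rangle\ \in\ \bbQ.
\]

Apply Theorem~\ref{integrality} with $\varepsilon=1/(2(p+1)L)$ and $d=m/2$. For large $m$ the class $(pt)^d\omega$ lifts to a $\bbT$-map $\omega'\colon\bbZ_{(p)}\wedge\Lambda^g_{\ell+}\to\Sigma^{j+2d}\bbZ_{(p)}$. Since $d<m$, the ring $\bbZ_{(p)}[t]/(pt)^m$ is torsionfree in degree $-2d$. Hence
\[
\omega'(z)=-p^d\varrho_m\,t^d.
\]
Because $\can(z)=0$, this element vanishes in $\bbZ/p^m[t^{\pm1}]$, see \eqref{coefficients}. So $v_p(\varrho_m)\ge m/2$. The numbers $\varrho_m$ converge to $\varrho$ in $\bbQ_p$, and we conclude that $\varrho=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By the theorems of Swan and Borel, $K_0(\bbZ C)_\bbQ$ is spanned by the free module and $K_r(\bbZ C)_\bbQ=0$ for even $r>0$. So the only summand with $r$ even is $H_n(BG;\bbQ)$. Consider an element of the kernel of $\mu_n$ which lies in the given sum. A non-zero multiple of it gives a relation
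\[
x\cdot1+\sum_\nu x_\nu\cdot b_\nu=0\quad\text{in }K_n(\bbS[G]).
\]
Here $x\in\pi^s_n(BG_+)$, the other terms are as in Proposition~\ref{detection}, the prime $p$ detects $(C_\nu,2i_\nu-1)$, and $b_\nu=\theta_{C_\nu}b_\nu$ rationally. We take conjugate $C_\nu$ to be equal.

The trace to $H_n(LBG;\bbZ_{(p)})$ kills each $x_\nu\cdot b_\nu$, since $LBC_\nu$ has no $p$-local homology in positive degrees. It sends $x\cdot1$ to the Hurewicz image of $x$ in the summand $H_n(BG;\bbZ_{(p)})$. So $x$ is torsion, and after passing to a further multiple we may omit it.

Suppose that our element is not zero. Write it with terms only from the summands in which it has a non-zero component. Let $j$ be the smallest $j_\nu$, and let $C$ have maximal order among the $C_\nu$ with $j_\nu=j$. Project the identity of Proposition~\ref{detection} to the components of $LBG$ which belong to generators of $C$. Only terms with $C_\nu=C$ remain.

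The group $W_GC$ acts freely on $\Gen(C)$, and two generators are conjugate in $G$ exactly when they lie in the same orbit. So the homology of these components in degree $j$ is
\[
H_j(BC_GC;\bbQ)\otimes_{\bbQ[W_GC]}\bbQ_p[\Gen(C)].
\]
By Lemma~\ref{cyclic} and the semisimplicity of $\bbQ[W_GC]$, the summand of the source of $\mu_n$ indexed by $C$ and $j$ injects into this group. Hence our element has component zero in that summand, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{novikov}]
The map in question is the restriction of $\mu_n$ to the summands with $C=\{1\}$. For an odd regular prime $p$ and all $r\ge1$, the map $K_r(\bbZ)_\bbQ\to K_r(\bbZ_p;\bbZ_p)_\bbQ$ is injective. This is the arithmetic input of \cite{BHM} and rests on work of Soul\'e \cite{So}, see also \cite[Section~2]{LRRV}. So Theorem~\ref{main} applies with $p=3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{whitehead}]
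Every prime $p$ not dividing $|C|$ detects $(C,1)$. Indeed $K_1(\bbZ C)_\bbQ=(\bbZ C)^\times\otimes_\bbZ\bbQ$, and $K_1(\bbZ_pC;\bbZ_p)$ is the quotient of $(\bbZ_pC)^\times$ by a finite group. An element of the source of $\mu_1$ involves only finitely many $C$. So Theorem~\ref{main} shows that
\[
\mu_1\colon H_1(BG;\bbQ)\oplus\bigoplus_{(C)}\bbQ\otimes_{\bbQ[W_GC]}\theta_C\,K_1(\bbZ C)_\bbQ\longrightarrow K_1(\bbZ G)_\bbQ
\]
is injective. The quotient of the target by the first summand is $\Wh(G)_\bbQ$, so the sum over $(C)$ injects into $\Wh(G)_\bbQ$. This injection factors through $\colim_H\Wh(H)_\bbQ$. By Artin induction the sum maps onto this colimit, and the claim follows.
\end{proof}

\section{Examples and Concluding Remarks}\label{sec:examples}

\begin{example}[Elements of order five]
Let $G$ be any group containing an element $g$ of order $5$ which is not conjugate to $g^2$, and put $C=\langle g\rangle$. Then $W_GC\subseteq\{\pm1\}$ acts trivially on $\Wh(C)_\bbQ\cong\bbQ$. By the injectivity of $\mu_1$, the unit $g+g^{-1}-1$ has infinite order in $\Wh(G)$.
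\end{example}

\begin{example}[Divisible homology]
There are finitely presented groups with $H_3(BG;\bbZ)\cong\bbQ$, see \cite{BDM}. For such a group Theorem~\ref{novikov} gives a copy of $\bbQ$ in $K_{4i+4}(\bbZ G)_\bbQ$ for every $i\ge1$. Divisible classes disappear when $BG$ is completed at $p$, so the argument of \cite{BHM} does not detect them.
\end{example}

\begin{remark}[What remains conditional]
Theorems~\ref{novikov} and~\ref{whitehead} are unconditional. So is the injectivity of $\mu_n$ on the sum of all summands with $r\le2$, by the argument just given. For non-trivial $C$ and $r\ge3$ one needs a detecting prime. The Leopoldt--Schneider conjecture for cyclotomic fields predicts that every prime not dividing $|C|$ will do, see \cite[Section~2]{LRRV}. Under that conjecture Theorem~\ref{main} makes $\mu_n$ injective for all $G$ and $n$.

We need one prime which serves finitely many given summands at once, whereas the arithmetic hypothesis of \cite{LRRV} allows all primes to be used together. We prove nothing about the summands coming from $K_{-1}(\bbZ C)$ or about surjectivity.
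\end{remark}

\end{document}
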